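\documentclass[12pt]{amsart}
\usepackage{amsmath}\usepackage{amssymb}

\def\cdh{{\mathrm{cdh}}}
\def\cO{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\bbHcdh}{\mathbb H_{\cdh}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Fil}{\mathrm{Fil}}
\def\Spec{\operatorname{Spec}}
\def\depth{\operatorname{depth}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
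\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\begin{document}

\title{$K$-regularity, depth and connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on the local structure of $K$-regular schemes.
First, $K$-regularity implies Serre's conditions in every characteristic:
a $K_{t+2}$-regular noetherian local ring of depth $t$ is regular, provided
that it contains a field or is formally equidimensional. The bound drops to
$t+1$ if the embedding dimension is large and $(t+1)!$ is invertible.
Second, higher du Bois singularities have differential forms of large depth
and links without rational cohomology in low positive degrees, whether or not
they are complete intersections. We also show that $1$-du Bois singularities
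are normal.
\end{abstract}
\maketitle

A commutative ring $A$ is called {\it $K_n$-regular} when
$K_i(A)\to K_i(A[t_1,\dots,t_r])$ is bijective for all $r$ and all $i\le n$.
Regular rings have this property for every $n$. Vorst \cite{Vorst} conjectured
that, for a $d$-dimensional algebra essentially of finite type over a field,
$K_{d+1}$-regularity forces regularity. Corti\~nas, Haesemeyer and Weibel
\cite{CHW} settled the case of characteristic zero. Kerz, Strunk and Tamme
\cite{KST}, following Geisser and Hesselholt \cite{GH}, settled that of
finite type algebras over perfect fields. Over imperfect fields their bound
grows with the $p$-rank, and in mixed characteristic they treat only
dimension one.

Later work, all in characteristic zero, suggests that the dimension is not
the relevant invariant. Haesemeyer and Weibel \cite{HW} showed that
$K_2$-regular algebras are normal, and $K_2$-regularity is known to imply
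regularity for local complete intersections \cite{Shen}, toric varieties
\cite{HHW} and finite quotient singularities \cite{SS}.

A noetherian ring is normal exactly when its local rings of depth at most one
are regular. Our first result (Theorem \ref{thm:main}) treats arbitrary depth
and arbitrary characteristic, with no condition on the residue field.

\begin{thm}\label{thmA}
Let $A$ be a noetherian local ring of depth $t$ which contains a field, or
whose completion is equidimensional.
\begin{enumerate}
\item[(a)] If $A$ is $K_{t+2}$-regular, then $A$ is regular.
\item[(b)] If $(t+1)!$ is invertible in $A$ and the embedding dimension of $A$
is at least $2t+3$, then $A$ is not $K_{t+1}$-regular.
\end{enumerate}
\end{thm}

Thus a $K_{n+1}$-regular excellent domain satisfies Serre's conditions
$(R_{n-1})$ and $(S_n)$; see Corollary \ref{cor:Serre}.

\begin{ex}
Let $\Z/p$ permute the variables of $\mathbb F_p[x_1,\dots,x_p]$ cyclically,
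where $p\ge5$. At the origin, the ring of invariants has dimension $p$ and
depth $3$ \cite{ES}. By \cite{KST} it is not $K_{p+1}$-regular.
By Theorem \ref{thmA} it is not $K_5$-regular, however large $p$ is.
\end{ex}

Our second result (Theorem \ref{thm:forms} and Corollary \ref{cor:link})
concerns $p$-du Bois singularities in the sense of \cite{HW}, also called
strict $p$-du Bois singularities. They include the singularities of all
$K_{p+1}$-regular affine varieties in characteristic zero
\cite[Proposition 2.7]{HW}.

\begin{thm}\label{thmB}
Let $X$ be a complex variety with $p$-du Bois singularities, and $x$ a
singular closed point. Put $h=p+1$ if the embedding dimension at $x$ is at
least $2p+2$, and $h=p$ otherwise. Then
\[
\depth\Omega^a_{X,x}\ge h\qquad\text{for all }a\le p,
\]
and the reduced rational cohomology of the link of $x$ vanishes in degrees
$\le h-2$.
\end{thm}

The same argument shows that $1$-du Bois singularities are normal
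(Corollary \ref{cor:normal}), which answers \cite[Question 3.2]{HW}.

\begin{rem}
We do not decide whether $K_2$-regularity implies regularity in general.
Also, for Cohen--Macaulay rings the bound in Theorem \ref{thmA}(a) exceeds
Vorst's by one. The strength of the theorem is that the dimension does not
appear in it.
\end{rem}

Both proofs start with a Koszul cohomology class and alternate two steps.
A bound on the poles of the class along the blow-up of the closed point
implies that sufficiently long products of differentials kill it.
Dividing by those differentials then improves the bound by one. Eventually
the class has positive order, and so vanishes. The first step is a version
for differential forms of the Koszul complex proof of the Brian\c con--Skoda
theorem \cite{LipT}, \cite{MMRS}. The second rests on a variant of the
de Rham--Saito division lemma \cite{Saito}.

\section{$K$-regularity implies descent for Hochschild homology.}
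\label{sec:descent}

In this section we extract the only consequence of $K$-regularity that we
need. In characteristic zero it goes back to \cite[Corollary 1.7]{CHW}.

We write $HH$ for derived Hochschild homology, taken over $\Z$ unless another
base is shown. A spectrum is {\it $n$-connective} if $\pi_i=0$ for $i<n$.
For a presheaf of spectra $\cE$ on noetherian schemes of finite dimension,
let $\cE_\cdh$ be its $cdh$-sheafification and $\cF_\cE$ the fiber of
$\cE\to\cE_\cdh$. We use three standard facts; see \cite[Section 2]{EHIK}.
\begin{enumerate}
\item The functor $\cE\mapsto\cE_\cdh$ commutes with colimits of presheaves,
since the sheaf condition only asks that certain squares be cartesian.
\item If $\cE$ is $c$-connective on affine schemes, then $\cE_\cdh(X)$ is
$(c-\dim X)$-connective.
\item Equivalences of $cdh$ sheaves are detected on stalks at henselian
valuation rings $V$. If $\cE$ is a functor on algebras which commutes with
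filtered colimits, then this stalk is $\cE(V)$.
\end{enumerate}

Let $B$ be an augmented connective associative $\Z$-algebra, in the derived
sense. Write $K^B(X)$ for the fiber of $K(X\otimes B)\to K(X)$, and put
$\Phi(B)=\cF_{K^B}$.

\begin{lem}\label{lem:Phi}
The functor $\Phi$ commutes with geometric realizations. If $B$ is a
polynomial ring, then $\Phi(B)=K^B$.
\end{lem}

\begin{proof}
The second assertion holds because valuation rings are $K$-regular
\cite[Theorem 1.3]{KM}. The first may be checked modulo each prime $p$ and
rationally. Truncating invariants, with coefficients in $B$, satisfy $cdh$
descent \cite[Theorems A.2 and B.3]{LT}.

The fiber of $K\to TC$ is truncating \cite{DGM}. So modulo $p$ we may replace
$K$ by $TC/p$, which commutes with geometric realizations of connective rings
\cite[Corollary 2.15]{CMM}. Both $HP(-\otimes\Q)$ and the fiber of
$K\otimes\Q\to HC^-(-\otimes\Q)$ are truncating \cite{G85}, \cite{G86}.
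So rationally we may replace $K$ by $HC(-\otimes\Q)[1]$, which also commutes
with geometric realizations. Now apply (1).
\end{proof}

\begin{prop}\label{prop:descent}
Let $(A,\mfm)$ be a $K_n$-regular noetherian local ring, with completion
$\widehat A$. Then the derived $\mfm$-adic completion of
$\cF_{HH}(\widehat A)$ is $n$-connective.
\end{prop}

\begin{proof}
Let $B_m$ be the symmetric algebra on the reduced simplicial chains of
$\Delta^m/\partial\Delta^m$. This simplicial ring is polynomial in each
degree, and equals $\Z$ in degrees $<m$. By Lemma \ref{lem:Phi},
$\Phi(B_m)(A)$ is the realization of a simplicial spectrum whose terms are
$(n+1)$-connective and vanish in degrees $<m$. Hence it is
$(m+n+1)$-connective.

Let $T_m$ be the free associative algebra on $\Z[m]$. The composite
\[
T_m\to B_m\to\Z\oplus\Z[m]
\]
has $2m$-connective fiber. Since $K$-theory preserves the connectivity of
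such maps, (2) shows that $\Phi(B_m)(X)\to\Phi(\Z\oplus\Z[m])(X)$ is onto on
$\pi_i$ for $i\le2m-\dim X$. By Dundas and McCarthy \cite{DM}, there is a
natural equivalence
\[
THH\simeq\operatorname{colim}_m K^{\Z\oplus\Z[m]}[-m-1].
\]
It follows that $\cF_{THH}(A)$ is $n$-connective. So is
$\cF_{HH}(A)=\cF_{THH}(A)\otimes_{THH(\Z)}\Z$.

Next consider the square formed by $\Spec A$, $\Spec\widehat A$ and their
punctured spectra. For polynomial $B$, the functor $K^B$ takes it to a
cartesian square \cite[Theorem 7.1]{TT}. Applying the preceding argument to
total fibers, we find that $\cF_{HH}$ does so too. Tensor with the
homological Koszul complex $Q$ on generators of $\mfm$. This kills the values
on the punctured spectra, so
$Q\otimes\cF_{HH}(\widehat A)\simeq Q\otimes\cF_{HH}(A)$ is $n$-connective.
The derived completion of $\cF_{HH}(\widehat A)$ is the limit of a tower whose
layers are finite extensions of copies of this object. Hence it is
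$n$-connective.
\end{proof}

\begin{cor}\label{cor:retract}
In this situation, let $G$ be a module over $HH(\widehat A)$ whose homology is
finitely generated over $\widehat A$ and lies in degrees $0,\dots,n-1$.
Then every module map $HH(\widehat A)\to G$ extends to $HH_\cdh(\widehat A)$.
\end{cor}

\begin{proof}
The obstruction is a map $\cF_{HH}(\widehat A)\to G$. As $G$ is derived
complete, it factors through an $n$-connective module, and is therefore zero.
\end{proof}

\section{Orders of vanishing.}\label{sec:order}

In this section and the next, $(A,\mfm,\kappa)$ is a noetherian local ring,
$X=\Spec A$, and $x_1,\dots,x_N$ are elements of $\mfm$. Let $\Lambda$ be the
exterior algebra over $\Z$ on symbols $dx_1,\dots,dx_N$ of homological degree
one. It acts on $HH(B)$ for every $A$-algebra $B$. To obtain a strict and
functorial action, resolve $B$ functorially by polynomial algebras over
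$\Z[x_1,\dots,x_N]$ and use the shuffle product with the chains
$1\otimes x_i$.

Fix a finite sequence $z=(z_i)$ generating a reduction of $\mfm$. Thus
$zV=\mfm V$ for every valuation ring $V$ over $A$. For a module $M$ we write
$\Kos\otimes M$ for the cohomological Koszul complex. Here $\Kos$ is the
exterior algebra on symbols $e_i$, and the differential is
$\delta=\sum z_ie_i\wedge-$.

\begin{defn}\label{defn:order}
Let $\Fil^w(\Kos\otimes\cO)$ be the subcomplex of $cdh$ sheaves whose term in
degree $i$ is $\Kos^i\otimes\mfm^{w+i}\cO$, where $\mfm^v=A$ for $v\le0$.
A class in $H^t(\Kos\otimes A)$ {\it has order $\ge w$} if its image in
$\bbHcdh^t(X,\Kos\otimes\cO)$ lifts to
$\bbHcdh^t(X,\Fil^w(\Kos\otimes\cO))$.

A homology class $\alpha$ of a dg $\Lambda$-module $M$ determines a map from
$\Lambda$ to a shift of $M$. We say that $\alpha$ is
{\it killed by $\Lambda^{>j}$} if this map factors through
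$\Lambda/\Lambda^{>j}$ in the derived category of $\Lambda$-modules.
For $j=-1$ this means that $\alpha=0$.
\end{defn}

For an $A$-algebra $B$, form the extended Rees algebra and its Hochschild
homology:
\[
\cR(B)=\bigoplus_{w\in\Z}\mfm^wB\cdot s^{-w},\qquad
\cH(B)=HH(\cR(B)/\Z[s]).
\]
They are graded by {\it weight}, with $s$ in weight $-1$. The algebra
$\Lambda[s]$ acts on $\cH(B)$ through the classes $d(x_i/s)$, which have
weight $1$. Let $\cM(B)$ be the Koszul complex of $\cH(B)$ on the elements
$z_i/s$, with each $e_i$ in weight $-1$. Setting $s=1$ gives a map
$\cM(B)\to\Kos\otimes HH(B)$, compatible with $\Lambda[s]\to\Lambda$.

\begin{lem}\label{lem:weight}
If $V$ is a valuation ring over $A$, then $\cM(V)$ is acyclic in positive
weights.
\end{lem}

\begin{proof}
If $\mfm V=0$ then $\cH(V)=HH(V)[s]$, and the claim is clear. Otherwise we may
assume that $\mfm V$ is generated by $\pi=z_1\ne0$. With $y=\pi/s$ we have
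$\cR(V)=V[s,y]/(sy-\pi)$. This is the derived tensor product of $V$ and
$\Z[s,y]$ over a polynomial ring $\Z[u]$, where $u$ maps to $\pi$ and to $sy$.
Hence
\[
\cH(V)\simeq HH(V)\otimes_{HH(\Z[u])}HH(\Z[s,y]/\Z[s]).
\]
The cone of $y$ on the last factor has homology $\Z[s]\oplus\Z[s]\,dy$, in
weights $\le1$. The other two rings lie in weight $0$, so the cone of $y$ on
$\cH(V)$ lies in weights $\le1$.

Each $z_i/s$ is a $V$-multiple of $y$. After a change of basis, $\cM(V)$ is
the Koszul complex on $(y,0,\dots,0)$. It is thus a sum of shifted copies of
this cone, each multiplied by a monomial in the $e_i$ containing $e_1$. Such
monomials have weight $\le-1$.
\end{proof}

\begin{prop}\label{prop:killed}
Let $j\ge-1$. If $\alpha\in H^t(\Kos\otimes A)$ has order $\ge-j$, then its
image in $\Kos\otimes HH_\cdh(A)$ is killed by $\Lambda^{>j}$.
\end{prop}

\begin{proof}
The complex $\Fil^{-j}(\Kos\otimes\cO)$ is the sheafified weight $-j$ part of
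the Koszul complex of $\cR$. So the image of $\alpha$ lifts to a class of
weight $-j$ in $\cM_\cdh(X)$. This class defines a $\Lambda[s]$-linear map
from $\Lambda[s]$ to a shift of $\cM_\cdh(X)$.

Setting $s=1$ identifies the weight $0$ part of $\Lambda[s]$ with $\Lambda$,
and the weight $j+1$ part with the ideal $\Lambda^{>j}$. Therefore the
restriction to $\Lambda^{>j}$ of the map defined by $\alpha$ factors
$\Lambda$-linearly through the weight $1$ part of $\cM_\cdh(X)$. That part is
acyclic by Lemma \ref{lem:weight}.
\end{proof}

\section{Division by differentials.}\label{sec:division}

We now prove a converse to Proposition \ref{prop:killed} which gains one
order of vanishing. Assume that $z$ generates $\mfm$ and consists of
$x_1,\dots,x_N$, possibly together with a prime number. Let $d:A\to\Omega$ be
a derivation into a finitely generated module, such that the $dx_i$ form a
basis of $\Omega\otimes\kappa$.

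Let $G=\bigoplus G^q$ be one of the following two strictly graded-commutative
$A$-algebras:
\begin{itemize}
\item the {\it shuffle algebra}, with $G^q=\Omega^{\otimes q}$ and the signed
shuffle product;
\item the {\it exterior algebra} of $\Omega$. In this case we assume that $d$
extends to a de Rham differential on $G$.
\end{itemize}
We regard $G$ and its quotients $G^{\le b}=G/G^{>b}$ as dg $\Lambda$-modules
with zero differential.

Fix integers $0\le a\le j<N$. The ideal $\Lambda^{>j-a}$ has a linear free
resolution (compare \cite{EFS}). Indeed, adjoining its monomial generators in
lexicographic order gives a filtration whose layers are quotients of $\Lambda$
by sets of variables, and these have linear resolutions. So
$\Lambda/\Lambda^{>j-a}$ has a graded free resolution $P_\bullet$ in which
$P_0=\Lambda$ and, for $q\ge1$, $P_q$ is finitely generated in degree $j-a+q$.
Let
\[
C=\Hom_\Lambda(P_\bullet,G)_a
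\]
be the complex of homomorphisms of degree $a$, with differential $D$.
Then $C^0=G^a$, and $C^q$ is a finite sum of copies of $G^{j+q}$ for $q\ge1$.

\begin{lem}\label{lem:exact}
Let $B$ be an $A$-algebra such that $r$ of the $dx_i$ map to a basis of a free
quotient of $\Omega\otimes_AB$. Suppose that $j+q<r$. Then
$H^q(C\otimes_AM)=0$ for every $B$-module $M$, and the projection of brutal
truncations $C^{\le q+1}\otimes_AB\to C^{\le q}\otimes_AB$ is $B$-linearly
null-homotopic.
\end{lem}

\begin{proof}
Renumber so that there are linear forms $\xi_1,\dots,\xi_r$ on
$\Omega\otimes_AB$ dual to $dx_1,\dots,dx_r$. Contraction with $\xi_i$ gives
an operator $\iota_i$ on $S=G\otimes_AM$; in the shuffle algebra we contract
the first tensor factor. For $i,l\le r$, the anticommutator of $\iota_i$ with
multiplication by $dx_l$ is $1$ if $i=l$, and $0$ otherwise.

It follows that multiplication by $dx_1$ is exact on $S$, and that
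$\iota_2,\dots,\iota_r$ preserve its kernel $dx_1S$. By induction,
\[
R\Hom_{\Lambda(dx_1,\dots,dx_r)}(\Z,S)=dx_1\cdots dx_r\,S,
\]
and this module lies in degrees $\ge r$. Now use the linear resolution of
$\Z$ over the exterior algebra on the remaining variables. If $\Z$ is placed
in degree $u$, we obtain $\Ext^q_\Lambda(\Z,S)_a=0$ whenever $a+u+q<r$.
The module $\Lambda/\Lambda^{>j-a}$ is filtered by such copies of $\Z$, with
$u\le j-a$. This proves the first assertion.

Let $Z_i$ be the cokernel of $C^{i-1}\otimes B\to C^i\otimes B$. For $i\le q$,
the first assertion says that $Z_i\to C^{i+1}\otimes B$ is a pure injection.
Its cokernel is finitely presented, so it splits. These splittings give the
null-homotopy.
\end{proof}

\begin{lem}\label{lem:Lefschetz}
Suppose that $j\le t$, that $N\ge t+j+2$, and that $(t+1)!$ is invertible in
$\kappa$. Then multiplication by $L=\sum_{i=1}^Ne_i\otimes dx_i$ is injective
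on $\Kos^j\otimes\Lambda^{t+1}\otimes\kappa$.
\end{lem}

\begin{proof}
The extra Koszul variable, if there is one, plays no role. So we consider
monomials $e_I\otimes dx_J$ with $I,J\subset\{1,\dots,N\}$, $|I|\le j$ and
$|J|=t+1$. The operator $L$ preserves $I\setminus J$ and $J\setminus I$.
Fix these sets, let $v$ be the number of indices outside them, and put
$u=|I\cap J|$. The elements $e_i\otimes dx_i$ commute, so on this summand $L$
is the inclusion matrix from $u$-subsets to $(u+1)$-subsets of a set with $v$
elements. We have $v\ge2u+1$ and $u\le t$. By Wilson's diagonal form
\cite{Wilson}, this matrix is injective whenever $v\ge 2u+1$ and $(u+1)!$ is
invertible.
\end{proof}

For an $A$-module $M$, let $\Psi M$ be the $cdh$ sheaf associated to the
functor
\[
B\longmapsto\mfm(M\otimes_AB)/(\mfm\text{-power torsion}).
\]
There is a natural map $\mfm M\to H^0_\cdh(X,\Psi M)$. The stalk of $\Psi M$
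at $V$ is an additive functor of the $V$-module $M\otimes_AV$. In particular
$\Psi A=\mfm\cO$.

\begin{prop}\label{prop:division}
Let $0\le a\le j\le t$. Assume that
$\dim_{\kappa(\mfq)}\Omega\otimes\kappa(\mfq)\ge t$ for every prime $\mfq$
of $A$, and that one of the following holds:
\begin{enumerate}
\item[(i)] $b=t+1$ and $N>t$;
\item[(ii)] $b=t$, $N\ge t+j+2$, $(t+1)!$ is invertible in $A$, and $G$ is the
exterior algebra.
\end{enumerate}
Suppose that $\alpha\in H^t(\Kos\otimes G^a)$ is killed by $\Lambda^{>j-a}$ in
$\Kos\otimes G^{\le b}$. Then $\alpha$ is represented by a cocycle in
$\Kos^t\otimes\mfm G^a$ whose class in $\bbHcdh^t(X,\Kos\otimes\Psi G^a)$
lifts to $\bbHcdh^t(X,\tau^{\le j}(\Kos\otimes\Psi G^a))$.
\end{prop}

\begin{proof}
Put $k=t-j$. Represent the factorization through $\Lambda/\Lambda^{>j-a}$
using $P_\bullet$, and take its component of degree $a$. This is a cocycle of
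total degree $t$ in $\Kos\otimes C^{\le b-j}$. It consists of elements
$c_q\in\Kos^{t-q}\otimes C^q$ such that $c_0$ represents $\alpha$ and, with
$c_{-1}=0$,
\begin{equation}\label{eq:cocycle}
\delta c_q=\pm Dc_{q-1}\qquad(0\le q\le b-j).
\end{equation}

Let a bar denote reduction modulo $\mfm$. We claim that $D\bar c_q=0$ for all
$q\le k$. Since $\bar\delta=0$, this follows from \eqref{eq:cocycle} except
when $q=k$ in case (ii). In that case, apply the de Rham differential to
\eqref{eq:cocycle} for $q=k$. The entries of $D$ are closed forms, so
reduction modulo $\mfm$ gives
\[
L\bar c_k=\pm D(\overline{dc_{k-1}}).
\]
Applying $D$, we get $LD\bar c_k=0$. The components of $D\bar c_k$ lie in
$\Kos^j\otimes\Lambda^{t+1}\otimes\kappa$, so they vanish by
Lemma \ref{lem:Lefschetz}. This proves the claim.

As $j+k=t<N$, Lemma \ref{lem:exact} shows that $C\otimes\kappa$ is exact in
degrees $\le k$. So $(\bar c_0,\dots,\bar c_k)$ is a coboundary in
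$\Kos\otimes C^{\le k}\otimes\kappa$. Subtracting the coboundary of a lift, we
may assume that $(c_0,\dots,c_k)$ lies in $\Kos\otimes\mfm C^{\le k}$. It then
defines a class in $\bbHcdh^t(X,\Kos\otimes\Psi C^{\le k})$, which goes to the
class of $c_0$ under the composite
\begin{equation}\label{eq:tower}
\Kos\otimes\Psi C^{\le k}\to\Kos\otimes\Psi C^{\le k-1}\to\cdots\to
\Kos\otimes\Psi C^0.
\end{equation}

Let $V$ be a valuation ring over $A$. The quotient of $\Omega\otimes_AV$ by
its torsion is free of rank $r\ge t$, and some $r$ of the $dx_i$ form a basis
of it. For $q<k$ we have $j+q<r$. By Lemma \ref{lem:exact}, each of the $k$
maps in \eqref{eq:tower} is null-homotopic on stalks, and hence zero on
cohomology sheaves.

If a map of complexes $M\to M'$ is zero on cohomology sheaves, then
$\tau^{\le i}M\to M'$ factors through $\tau^{\le i-1}M'$ in the derived
category. A hypercohomology class of degree $t$ always lifts to
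$\tau^{\le t}$. After $k$ steps it therefore lifts to
$\tau^{\le t-k}=\tau^{\le j}$.
\end{proof}

\section{$K$-regularity implies Serre's conditions.}\label{sec:Serre}

Until Theorem \ref{thm:main}, $A$ is a complete noetherian local ring of
depth $t$ which is not regular. We treat two cases together:
\begin{enumerate}
\item[(a)] $n=t+2$;
\item[(b)] $n=t+1$, the integer $(t+1)!$ is invertible in $A$, and $A$ has
embedding dimension at least $2t+3$.
\end{enumerate}
Our goal is to show that $A$ is not the completion of a $K_n$-regular
noetherian local ring, provided that it contains a field or is
equidimensional.

Write $A=W/I$ with $W=R[[x_1,\dots,x_N]]$. Here $R$ is a coefficient field if
$A$ contains a field and a Cohen ring otherwise, and the $x_i$ give a basis of
$\mfm/(\mfm^2+\mfm_RA)$. Let $\Omega$ be the quotient of $\bigoplus A\,dx_i$
by the elements $\sum(\partial f/\partial x_i)\,dx_i$ with $f\in I$. Then the
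$dx_i$ form a basis of $\Omega\otimes\kappa$. In case (b) we have $N\ge2t+2$.

In case (a), let $G$ be the shuffle algebra. By the Leibniz rule, the formula
\[
a_0\otimes\cdots\otimes a_q\longmapsto a_0\,da_1\otimes\cdots\otimes da_q
\]
kills Hochschild boundaries, and it respects shuffle products. In case (b),
let $G$ be the exterior algebra, and use $a_0\,da_1\wedge\cdots\wedge da_q/q!$
for $q\le t$ instead. In both cases we obtain a map of algebras
$HH(A)\to G^{\le n-1}$. If $A$ is the completion of a $K_n$-regular ring, this
map extends to $HH_\cdh(A)$ by Corollary \ref{cor:retract}. Then
Proposition \ref{prop:killed} gives the following, for every $j\ge-1$ and every
sequence $z$ as in Section \ref{sec:order}:
\begin{equation}\label{eq:killed}
\text{a class of order $\ge-j$ is killed by $\Lambda^{>j}$ in
$\Kos\otimes G^{\le n-1}$.}
\end{equation}

\begin{lem}\label{lem:rank}
Suppose that $A$ contains a field, or is equidimensional of dimension $>t$.
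Then $N>t$, and $\dim\Omega\otimes\kappa(\mfq)\ge t$ for every prime $\mfq$.
\end{lem}

\begin{proof}
Put $\epsilon=\dim R\in\{0,1\}$. Every minimal prime $\mfp$ satisfies
$\dim A/\mfp\ge t+\epsilon$. This is the hypothesis if $\epsilon=1$, and is
\cite[Theorem 17.2]{Mat} if $\epsilon=0$. Since $A$ is not regular,
$N+\epsilon>\dim A\ge t+\epsilon$.

Regard $\mfq$ as a prime of $W$. Elements of $I$ whose gradients are
independent over $\kappa(\mfq)$ form part of a regular system of parameters of
$W_\mfq$. Their number is thus at most the height of $IW_\mfq$, which is at
most $(N+\epsilon)-(t+\epsilon)=N-t$.
\end{proof}

\begin{prop}\label{prop:general}
Under the hypotheses of Lemma \ref{lem:rank}, $A$ is not the completion of a
$K_n$-regular noetherian local ring.
\end{prop}

\begin{proof}
Suppose that it is. Let $z$ consist of the $x_i$, together with the residue
characteristic if $R$ is a Cohen ring. Since $A$ has depth $t$, there is a
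nonzero $\alpha\in H^t(\Kos\otimes A)$. Any such class has order $\ge-t$.

Assume that $\alpha$ has order $\ge-j$, where $0\le j\le t$. By
\eqref{eq:killed} and Lemma \ref{lem:rank}, Proposition \ref{prop:division}
applies with $a=0$ and $b=n-1$. Since
\[
\tau^{\le j}(\Kos\otimes\mfm\cO)\subset\Fil^{1-j}(\Kos\otimes\cO),
\]
it shows that $\alpha$ has order $\ge1-j$. By induction, $\alpha$ has order
$\ge1$. Now \eqref{eq:killed} for $j=-1$ says that $\alpha$ vanishes in
$\Kos\otimes G^{\le n-1}$. This complex has $\Kos\otimes A$ as a direct
summand, so $\alpha=0$, a contradiction.
\end{proof}

In mixed characteristic the generic rank of $\Omega$ can be $\dim A-1$, so
Cohen--Macaulay rings need a separate argument.

\begin{prop}\label{prop:CM}
Suppose that $A$ is Cohen--Macaulay, contains no field, and has infinite
residue field. Then $A$ is not the completion of a $K_n$-regular noetherian
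local ring.
\end{prop}

\begin{proof}
Suppose that it is. We have $\dim A=t$, and $N\ge t$ because $A$ is not
regular. First let $z=(z_1,\dots,z_t)$ generate a reduction of $\mfm$, so that
$H^t(\Kos\otimes M)=M/zM$.

In case (b), the class of each $x_i$ in $A/zA$ has order $\ge1-t$. By
\eqref{eq:killed}, $x_i\,dx_J\in zG^t$ whenever $|J|=t$. Apply the de Rham
differential and reduce modulo $\mfm$ and the $dz_l$. We find that the
$(t+1)$-st exterior power of a vector space of dimension $\ge N-t$ vanishes.
This contradicts $N\ge2t+2$.

In case (a), the class of $1$ in $A/zA$ has order $\ge-t$. If $N>t$, then
\eqref{eq:killed} gives $dx_1\cdots dx_{t+1}\in zG^{t+1}$. This is impossible,
as that shuffle product is nonzero in $G\otimes\kappa$.

There remains case (a) with $N=t$. Then $A=W/(f)$ with $f\in\mfn^2$, where
$\mfn$ is the maximal ideal of $W$. We now take $z=(p,x_1,\dots,x_t)$, where
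$p$ is the residue characteristic. In the rest of the proof tensor products
are derived, so that $\Kos\otimes M\simeq(M\otimes_W\kappa)[-t-1]$.
Let $\alpha$ generate $H^t(\Kos\otimes A)=\pi_1(A\otimes_W\kappa)$. Since
$f\in\mfn^2$, it has a representative with coefficients in $\mfm$, and so has
order $\ge1-t$. By Proposition \ref{prop:killed}, the class
\[
\beta=dx_1\cdots dx_t\cdot\alpha\in\pi_{t+1}(HH(A)\otimes_W\kappa)
\]
vanishes in $HH_\cdh(A)\otimes_W\kappa$. But $\cF_{HH}(A)\otimes_W\kappa$ is
$(t+2)$-connective by Proposition \ref{prop:descent}. Hence $\beta=0$.

We show that in fact $\beta\ne0$. Put
$E=\kappa\otimes_{\kappa[[x_1,\dots,x_t]]}\kappa$, so that
$\pi_*E=\Lambda\otimes\kappa$. There is a natural map
$HH(W)\otimes_W\kappa\to E$. Writing $A=W\otimes_{\Z[y]}\Z$ with $y\mapsto f$,
we obtain a map
\[
HH(A)\otimes_W\kappa\to E\otimes_{HH(\Z[y])}\Z.
\]
The simplicial commutative ring $HH(\Z[y])$ is free on $y$ and $dy$. Both go
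to zero in $\pi_*E$, because $f\in\mfn^2$. So $HH(\Z[y])\to E$ factors through
$\Z$, up to homotopy. With $S=\Z\otimes_{\Z[y]}\Z$, this identifies
\[
E\otimes_\kappa(\kappa\otimes_WA)=E\otimes_{\Z[y]}\Z
\longrightarrow E\otimes_{HH(\Z[y])}\Z
\]
with the split injection $E\otimes S\to E\otimes HH(S)$. The image of $\beta$
is the image of the nonzero class $dx_1\cdots dx_t\otimes\alpha$ on the left.
Thus $\beta\ne0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $A$ be a noetherian local ring of depth $t$ which is not regular. Assume
that $A$ contains a field or that $\widehat A$ is equidimensional. Then $A$ is
not $K_{t+2}$-regular. If $(t+1)!$ is invertible in $A$ and the embedding
dimension is at least $2t+3$, then $A$ is not $K_{t+1}$-regular.
\end{thm}

\begin{proof}
Completion preserves depth, dimension and embedding dimension. If $A$ contains
a field or is not Cohen--Macaulay, apply Proposition \ref{prop:general} to
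$\widehat A$. Otherwise replace $A$ by $A[u]_{\mfm[u]}$, which has the same
three invariants and an infinite residue field. This is allowed because
$K_n$-regularity passes to polynomial rings and to localizations
(\cite[1.9]{Vorst}; see also \cite{vdK}). Then apply
Proposition \ref{prop:CM} to the completion.
\end{proof}

\begin{cor}\label{cor:Serre}
Let $A$ be a noetherian ring which contains a field, or is a universally
catenary domain. If $A$ is $K_{n+1}$-regular, then it satisfies $(R_{n-1})$
and $(S_n)$.
\end{cor}

\begin{proof}
The local rings of a universally catenary domain have equidimensional
completions \cite[Theorem 31.7]{Mat}. So in either case every $A_\mfp$ of
depth at most $n-1$ is regular, by Theorem \ref{thm:main}.
\end{proof}

\section{The case of higher du Bois singularities.}\label{sec:duBois}

In this section $k$ is a field of characteristic zero, and differential forms
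are taken over $k$. For an algebra $A$ essentially of finite type over $k$,
saying that $X=\Spec A$ has {\it $p$-du Bois singularities} means that
$\Omega^a_A\to R\Gamma_\cdh(X,\Omega^a)$ is a quasi-isomorphism for all
$a\le p$. We apply Proposition \ref{prop:division} to classes with
coefficients in $\Omega^a_A$.

\begin{thm}\label{thm:forms}
Let $A$ be the local ring at a singular closed point of a scheme of finite
type over $k$, and let $N$ be its embedding dimension. Put $h=p+1$ if
$N\ge2p+2$, and $h=p$ otherwise. If $\Spec A$ has $p$-du Bois singularities,
then $\depth\Omega^a_A\ge h$ for all $a\le p$.
\end{thm}

\begin{proof}
Let $z=(x_1,\dots,x_N)$ generate $\mfm$, and take $G=\Omega^\bullet_A$, the
exterior algebra of $\Omega=\Omega^1_A$. The $dx_i$ form a basis of
$\Omega\otimes\kappa$. Filter the $cdh$ sheaf of algebras $\Omega^\bullet$ by
\[
\Fil^w\Omega^\bullet=\mfm^w\Omega^\bullet+
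\mfm^{w-1}d\mfm\wedge\Omega^\bullet\qquad(w\ge1),
\]
and by $\Fil^w\Omega^\bullet=\Omega^\bullet$ for $w\le0$. Let
$\Fil^w(\Kos\otimes\Omega^\bullet)$ have the term
$\Kos^i\otimes\Fil^{w+i}\Omega^\bullet$ in degree $i$, and define the order of
a class as in Definition \ref{defn:order}.

Let $V$ be a valuation ring over $A$. By local uniformization,
$\Omega^\bullet_V$ is torsion-free. If $\mfm V=0$, then
$\Fil^1\Omega^\bullet_V=0$. If $\mfm V=\pi V\ne0$, then
\[
\Fil^w\Omega^\bullet_V=
\pi^{w-1}(\pi\Omega^\bullet_V+d\pi\wedge\Omega^\bullet_V)\qquad(w\ge1).
\]
This shows that the filtration is multiplicative, and that $\pi$ maps
$\Fil^w\Omega^\bullet_V$ isomorphically onto $\Fil^{w+1}\Omega^\bullet_V$ for
$w\ge1$. Hence $\Fil^1(\Kos\otimes\Omega^\bullet)$ is acyclic. The proof of
Proposition \ref{prop:killed} now applies with
$\bigoplus_w\Fil^w\Omega^\bullet$ in place of $\cH$. By the du Bois
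hypothesis we conclude that, for $u\ge-1$ and $b\le p$,
\begin{equation}\label{eq:killed2}
\text{a class of order $\ge-u$ is killed by $\Lambda^{>u}$ in
$\Kos\otimes G^{\le b}$.}
\end{equation}
The description of the stalks also shows that $\Omega^a_A$ maps to
$\Fil^a\Omega^a$, and that $\Psi\Omega^a_A$ maps to $\Fil^{a+1}\Omega^a$.

We claim that $H^t(\Kos\otimes\Omega^a_A)=0$ whenever $a\le p$, $t<h$ and
$t\le\depth A$. The last condition implies that $N>t$ and that every component
of $X$ has dimension $\ge t$. So $\dim\Omega\otimes\kappa(\mfq)\ge t$ for all
primes $\mfq$.

Any class $\alpha\in H^t(\Kos\otimes\Omega^a_A)$ has order $\ge a-t$. Suppose
that it has order $\ge a-j$, where $a\le j\le t$. By \eqref{eq:killed2} we may
apply Proposition \ref{prop:division}, in case (i) if $t<p$ and in case (ii)
if $t=p$. As $\tau^{\le j}(\Kos\otimes\Psi\Omega^a_A)$ maps to
$\Fil^{a+1-j}(\Kos\otimes\Omega^a)$, the class $\alpha$ has order $\ge a+1-j$.
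By induction it has order $\ge1$, and so vanishes by \eqref{eq:killed2}.
This proves the claim.

Since $H^t(\Kos\otimes A)\ne0$ for $t=\depth A$, the case $a=0$ gives
$\depth A\ge h$. The claim therefore holds for all $t<h$, which proves the
theorem.
\end{proof}

\begin{ex}
The bound $p+1$ cannot be raised. The cone over a smooth quadric, in $2p+2$
variables, has minimal exponent $p+1$ and so is $p$-du Bois \cite{MOPW}. It
has dimension $2p+1$, and at the vertex its module of $p$-forms has projective
dimension $p$, hence depth $p+1$.
\end{ex}

\begin{cor}\label{cor:link}
Let $X$ be a complex variety with $p$-du Bois singularities, let $x$ be a
singular closed point, and let $h$ be as above. Then the reduced rational
cohomology of the link of $x$ vanishes in degrees $\le h-2$.
\end{cor}

\begin{proof}
The du Bois complex computes the complex cohomology of both $X$ and
$X\setminus\{x\}$ \cite{duBois}. Its filtration gives a spectral sequence
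\[
E_1^{a,q}=\mathbb H^q_x(X,\underline{\Omega}^a_X)\Longrightarrow
H^{a+q}_x(X(\mathbb C),\mathbb C),\qquad a,q\ge0.
\]
If $a+q<h$, then $a\le p$ and $q<h$, so $E_1^{a,q}=0$ by
Theorem \ref{thm:forms}. Finally, $H^i_x$ is the reduced cohomology of the
link in degree $i-1$.
\end{proof}

\begin{cor}\label{cor:normal}
A scheme essentially of finite type over $k$ with $1$-du Bois singularities is
normal.
\end{cor}

\begin{proof}
If not, it has a singular local ring $A$ of depth at most $1$. After enlarging
the ground field as in the proof of \cite[Theorem 2.6]{HW}, we are in the
situation of Theorem \ref{thm:forms} with $p=1$. Thus $\depth A=1$. By
\cite[Theorem 2.6]{HW} we have $\dim A\ge2$, so $N\ge3$.

Let $\alpha=\sum a_ie_i$ represent a nonzero class in $H^1(\Kos\otimes A)$.
Then $a_ix_l=a_lx_i$ for all $i$ and $l$. Since $\mfm$ is not principal, no
$a_i$ is a unit, and so $\alpha$ has order $\ge0$. By \eqref{eq:killed2} and
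Proposition \ref{prop:division}(ii), with $a=j=0$ and $t=1$, it has order
$\ge1$. By \eqref{eq:killed2} again its class is zero, a contradiction.
\end{proof}

\begin{question}
Is every $K_{t+1}$-regular noetherian local ring of depth $t$ regular? In
Proposition \ref{prop:division}, forms of degree $t+1$ serve only to prove the
single equation $D\bar c_k=0$. Lemma \ref{lem:Lefschetz} can replace them, but
not when the embedding dimension or the residue characteristic is small.
\end{question}

\begin{question}
Corollary \ref{cor:link} sees only rational cohomology. Is there an $n$ such
that every singular point of a $K_n$-regular complex affine variety has a
simply connected link? The result of \cite{SS} on quotient singularities
points in this direction.
\end{question}

\end{document}
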